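\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assum}[thm]{Assumption}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\MF}{\mathrm{MF}}
\newcommand{\wt}{\mathrm{wt}^{\min}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
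\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Categorical wall-crossing and the DT/PT correspondence]{Categorical wall-crossing for framed quivers and the DT/PT correspondence for all local surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a categorical wall-crossing formula for framed representations of an arbitrary quiver across any generic wall. It is a semiorthogonal decomposition into products of quasi-BPS categories with derived categories of moduli spaces from the other side of the wall. For the three loop quiver it is the local categorical DT/PT correspondence of P\u adurariu--Toda. The proof applies to matrix factorizations on smooth stacks for which only the critical locus has a good moduli space. We deduce the categorical DT/PT correspondence for all local surfaces and all curve classes, reduced or not.
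\end{abstract}
\maketitle

\section{Introduction}
We extend the categorical wall-crossing formula of P\u adurariu and Toda \cite[Theorem 1.1]{PT3} in two directions. First, we replace their DT/PT quivers by arbitrary framed quivers. Second, we prove the global formula predicted in \cite[Subsection 1.3]{PT3} for every local surface and every curve class. Both results are deduced from Theorem \ref{thm:general}. Throughout, dg-categories are understood to be idempotent completed.

\subsection{The categorical wall-crossing formula for framed quivers}
Let $Q$ be a finite quiver with vertex set $Q_0$ and Euler form $\chi$. For $a,b\in\mathbb{N}^{Q_0}$, add a vertex $0$ with $a_i$ arrows $0\to i$ and $b_i$ arrows $i\to 0$. Fix $d\in\mathbb{N}^{Q_0}$ and $\theta\in\Q^{Q_0}$, and extend $\theta$ to the new vertex so that it vanishes on $(1,d)$. Put $G(d)=\prod_{i\in Q_0}GL(d^i)$ and
\[
\X(1,d):=R(1,d)^{\theta\text{-ss}}/G(d),\qquad
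\Lambda:=\{e\in\mathbb{N}^{Q_0}\mid 0\neq e\leq d,\ \theta\cdot e=0\},
\]
where $R(1,d)$ is the space of representations of dimension $(1,d)$. Let $I(d)$ (resp.~$P(d)$) be the open substack of representations with no quotient (resp.~no subrepresentation) of dimension $(0,e)$ for $e\in\Lambda$. These are the smooth quasi-projective moduli spaces on the two sides of $\theta$.

We assume that there is $r\in\Q_{\geq0}^{Q_0}$ such that, for all $e,e'\in\Lambda$,
\begin{equation}\label{hyp}
\chi(e,e')=\chi(e',e),\qquad r\cdot e=(a-b)\cdot e+\chi(e,d)-\chi(d,e).
\end{equation}
This holds for every $\theta$ if $Q$ is symmetric and $a\geq b$. It is also no restriction for \emph{arbitrary} $Q,a,b$ if $\theta$ is a generic point of a wall. Indeed, $\Lambda$ then lies on a ray, so \eqref{hyp} holds with $r=(c,\ldots,c)$ for some $c\in\Q$. Reversing all arrows changes the sign of $c$ and exchanges $I(d)$ with $P(d)$.

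For $e\in\Lambda$, let $\X(e)$ be the stack of $\theta$-semistable representations of $Q$ of dimension $e$. For $\gamma\in\Q^{Q_0}$, regarded as a rational character of $G(e)$, let $\mathbb{M}(e;\gamma)\subset D^b(\X(e))$ be the quasi-BPS category with center $\gamma$, see Subsection \ref{sub:windows}. It is zero unless $\gamma\cdot e\in\Z$.

\begin{thm}\label{thm:quiver}
Assume \eqref{hyp}. Let $\delta\in\Q^{Q_0}$ satisfy $2\delta\cdot e\notin\Z$ for all $e\in\Lambda$. Put $m=r$ if all $r_i>0$, and $m=r+(\varepsilon,\ldots,\varepsilon)$ for a rational $0<\varepsilon\ll1$ otherwise. There is a semiorthogonal decomposition
\[
D^b(I(d))=\Big\la \big(\boxtimes_{j=1}^k\mathbb{M}(d_j;\gamma_j)\big)\boxtimes D^b(P(d'))\Big\ra .
\]
The summands are indexed by $d=d_1+\cdots+d_k+d'$ with $k\geq0$ and $d_j\in\Lambda$, and by rational numbers $1\geq\lambda_1>\cdots>\lambda_k>0$. The vector $\gamma_j$ is defined by
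\begin{equation}\label{gamma}
\gamma_j\cdot e=\Big(\delta-\lambda_jm-\frac b2\Big)\cdot e+\frac12\chi\Big(e,d'+\sum_{i>j}d_i\Big)-\frac12\chi\Big(\sum_{i<j}d_i,e\Big)
\end{equation}
for $e\in\Z^{Q_0}$. The summands are ordered by decreasing $\sum_j\lambda_j^2\,m\cdot d_j$.
\end{thm}

Take the three loop quiver with framing $(a+r,a)$, $\theta=0$ and $\delta=-\mu$. With $w_j=\gamma_jd_j$, the integers $v_j$ of \cite[Theorem 1.1]{PT3} satisfy $v_j/d_j=-\mu-a/2-r\lambda_j$. We recover that theorem for $r=1$, and its extension by Chuang \cite{Ch} for $r\geq1$. (Their statements are locally constant in $\mu$, so $\mu$ may be taken rational.) Decompositions of this form were also known for Grassmannian flips \cite{Tcon}, and for symmetric quivers with no arrows into the framing vertex \cite{PT0,PTq}.

\subsection{The categorical DT/PT correspondence for local surfaces}
Let $S$ be a smooth projective surface and $X=\mathrm{Tot}_S(\omega_S)$. For a curve class $\beta$ and $n\in\Z$, Toda \cite{T} defined categories $\mathcal{DT}_X(\beta,n)$ and $\mathcal{PT}_X(\beta,n)$ attached to the Hilbert scheme of curves and to the moduli space of stable pairs on $X$. Let $\mathbb{T}_X(d)_v$ be the quasi-BPS category of $d$ points and weight $v$ \cite{P2,PT2}. We recall the definitions in Section \ref{sec:surface}.

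\begin{thm}\label{thm:surface}
For every $S$, $\beta$ and $n$, there is a semiorthogonal decomposition
\[
\mathcal{DT}_X(\beta,n)=\Big\la\big(\boxtimes_{j=1}^k\mathbb{T}_X(d_j)_{v_j}\big)\boxtimes\mathcal{PT}_X(\beta,n')\ \Big|\ -1<\frac{v_1}{d_1}<\cdots<\frac{v_k}{d_k}\leq0\Big\ra,
\]
where $k\geq0$, $d_j\geq 1$, $v_j\in\Z$ and $d_1+\cdots+d_k+n'=n$.
\end{thm}

For reduced classes this is \cite[Theorem 1.1]{PT2}, and the general case is stated there as an expectation. Taking the summand with $k=0$, and comparing with the case $\beta=0$, we obtain the following. Its first assertion is \cite[Conjecture 1.3.2]{T} for the idempotent completed categories.

\begin{cor}
There is a fully faithful functor $\mathcal{PT}_X(\beta,n)\hookrightarrow\mathcal{DT}_X(\beta,n)$, and
\[
K(\mathcal{DT}_X(\beta,n))\cong\bigoplus_{n'\leq n}K\big(\mathcal{DT}_X(0,n-n')\boxtimes\mathcal{PT}_X(\beta,n')\big).
\]
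\end{cor}

We do not treat compact Calabi-Yau 3-folds, or walls for unframed quivers.

\subsection{Ingredients and earlier work}
The proof in \cite{PT2} is local over the good moduli space of a stack of pairs on $S$. For non-reduced classes such a space need not exist, and only the stack of pairs on $X$ has one. We write the latter as a global critical locus and argue directly on the ambient smooth stack, using only the weights of fibers at critical points.

The indexing of summands by rational cocharacters and their ordering by a quadratic norm are due to Bu--P\u adurariu--Toda \cite{BPT}, building on \v Spenko--Van den Bergh \cite{SVdB}. The results of \cite{BPT} assume that the ambient stack is quasi-symmetric and has a good moduli space. We assume neither, so we prove the variant that we need. Proposition \ref{prop:window} is a version of the magic window theorem of Halpern-Leistner--Sam \cite{HLS}, and our weight estimates use the local cohomology method of Teleman \cite{Te} and Halpern-Leistner \cite{HL}. The use of two symmetrizations, one for each side of the wall, comes from \cite{PT3}.

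\section{Preliminaries}

\subsection{Notations}
We work over $\C$. Verdier quotients and tensor products $\boxtimes$ are idempotent completed. In a semiorthogonal decomposition there are no morphisms from right to left.

Let $G$ be a connected reductive group acting on a smooth quasi-affine scheme $Y$ of finite type, and let $\Y=Y/G$. Cocharacters are always rational, and we regard them as elements of $\g$. A cocharacter $\lambda$ has a Levi subgroup $L$, a parabolic subgroup $P$, a fixed stack $\Y^\lambda=Y^\lambda/L$, and an attracting locus
\[
Y^\lambda\xleftarrow{\ q\ }Y^{\lambda\geq0}\xrightarrow{\ \iota\ }Y.
\]
Here $q$ is an affine space bundle and $\iota$ is a locally closed immersion.

For a virtual representation $H$ and a cocharacter $\nu$, we write $H^\nu$, $H^{\nu>0}$, $H^{\nu<0}$ for the parts of zero, positive and negative weight. Let $\la\nu,H\ra$ be the weight of $\det H$, and put $\la\nu,H\ra_+:=\la\nu,H^{\nu>0}\ra$. Then
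\begin{equation}\label{dual}
\tfrac12\la\nu,H+H^\vee\ra_+=\la\nu,H\ra_+-\tfrac12\la\nu,H\ra .
\end{equation}
For a representation $H$, let $\wt_\nu(H)$ be its smallest weight, with $\wt_\nu(0)=+\infty$. Line bundles are written additively.

\subsection{Matrix factorizations}
Let $w$ be an invariant function on $Y$ which vanishes at every point of the critical scheme $U=\mathrm{Crit}(w)$. Let $\MF(\Y,w)$ be the category of matrix factorizations, either ungraded, or graded by a $\C^*$-action which commutes with $G$ and gives $w$ weight two. For $w=0$ and the trivial action, the graded category is $D^b(\Y)$.

For $y\in w^{-1}(0)$, let $\F_y$ be the total cohomology of the derived fiber of $\F$ at $y$. It is a finite dimensional representation of the stabilizer $G_y$. We use the following standard facts, see \cite{PV,Pr} and \cite[Chapter 2]{T}.
\begin{itemize}
\item The support $\{y\mid\F_y\neq0\}$ is a closed subset of $U$, and is empty only if $\F=0$.
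\item The categories $\MF$ satisfy Zariski descent. Restriction to an invariant open subset is the quotient by the objects supported on its complement.
\end{itemize}
Note that $\mathrm{Crit}(w|_{Y^\lambda})=U^\lambda$. So the $\lambda$-weights of an object of $\MF(\Y^\lambda,w)$ are detected by its fibers at the points of $U^\lambda$.

\subsection{Framed walls}\label{sub:framed}
Fix a representation $V=\bigoplus_iV_i$ of $G$ and rational numbers $r=(r_i)$ of any sign. Define classes in rational K-theory
\[
\sT:=TY-\g,\qquad \sS:=\sT-\sum_ir_iV_i .
\]

\begin{assum}\label{ass}
The stack $U/G$ has a good moduli space. For every $x\in U$ with closed orbit, there is an isomorphism $G_x\cong\prod_jGL(W_j)$ such that:
\begin{enumerate}[(a)]
\item $V$ is a sum of copies of $\C$ and of the $W_j$, and every $W_j$ occurs;
\item $T_xU/\g x$ embeds in a sum of copies of $\C$, $W_j$, $W_j^\vee$ and $\Hom(W_j,W_k)$;
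\item the virtual representation $\sS_x$ is self-dual.
\end{enumerate}
\end{assum}

This assumption is in force until the end of Subsection \ref{sub:equiv}. We write $\lambda\succeq0$ if all weights of $\lambda$ on $V$ are non-negative, and define $\lambda\preceq0$ and $\lambda\preceq1$ similarly. A \emph{projector} is a non-zero cocharacter which fixes a point of $U$ and has weights in $\{0,1\}$ on $V$.

The map from $U$ to the good moduli space is affine and invariant. Hence $U^{\lambda\geq0}=U\cap Y^{\lambda\geq0}$ is closed in $Y$. Set
\[
Z^-:=\bigcup_{0\neq\lambda\succeq0}U^{\lambda\geq0},\qquad
Z^+:=\bigcup_{0\neq\lambda\preceq0}U^{\lambda\geq0},\qquad
\Y^\pm:=(Y\setminus Z^\pm)/G .
\]

Let $x\in U$ have closed orbit. Luna's slice theorem \cite{Lu1} gives an affine $G_x$-scheme $U'$ and a map $U'/G_x\to U/G$ which is the base change of an \'etale neighborhood of $x$ in the good moduli space. We may assume that $U'$ is closed in the sum of $T_xU/\g x$ and a trivial representation. By (b), there is then an equivariant closed immersion
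\begin{equation}\label{slice}
U'\hookrightarrow R_x,
\end{equation}
where $R_x$ is the space of representations of a quiver with the spaces $W_j$ at its ordinary vertices and $\C$ at a framing vertex. Limits along cocharacters are taken inside fibers over the good moduli space. So the preimage of $Z^-$ (resp.~$Z^+$) in $U'$ consists of the representations with a non-zero subrepresentation (resp.~quotient) vanishing at the framing vertex. In particular $Z^\pm$ are closed.

\begin{lemma}\label{lem:special}
If a torus $T\subset G$ fixes $y\in U$, then it fixes a point $x\in U$ with closed $G$-orbit such that $x$ and $y$ lie in the same component of $Y^T$, and every $T$-weight of $\F_y$ occurs in $\F_x$ for every $\F$.
\end{lemma}
\begin{proof}
Let $G^T$ be the centralizer of $T$, which is connected. Take $x$ in a closed $G^T$-orbit in the closure of $G^Ty$. Its $G$-orbit is closed by Luna's criterion \cite{Lu2}, applied to the affine fiber over the good moduli space. The last claim holds because each weight summand of $\F|_{Y^T}$ has closed, $G^T$-invariant support.
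\end{proof}

Fix positive rational numbers $m=(m_i)$. We identify $m$ and $r$ with the characters $\sum m_i\det V_i$ and $\sum r_i\det V_i$. For commuting cocharacters, put
\[
(\lambda,\nu):=\sum_im_i\operatorname{tr}(\lambda\nu\,|\,V_i),\qquad\|\nu\|^2:=(\nu,\nu).
\]
By Lemma \ref{lem:special}, on any torus which fixes a point of $U$ this form is positive definite and $\sS$ is self-dual. Moreover, projectors are integral.

\subsection{Window categories}\label{sub:windows}
Let $\delta\in\mathrm{Pic}(\Y)_\Q$. For $y\in U$ and a cocharacter $\nu$ of $G_y$, define
\[
h(y,\nu):=\tfrac12\la\nu,\sS_y\ra_+,\qquad
f_\F(y,\nu):=-\wt_\nu(\F_y)-h(y,\nu)+\la\nu,\delta_y\ra .
\]
Let $\W(\Y;\delta)\subset\MF(\Y,w)$ be the thick subcategory of objects with $f_\F\leq0$. Equivalently, the $\nu$-weights of $\F_y$ always lie in $\la\nu,\delta_y\ra+[-h(y,\nu),h(y,\nu)]$. We call $\delta$ \emph{generic} if $2\la\tau,\delta_y\ra\notin\Z$ whenever a projector $\tau$ fixes $y\in U$.

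The quasi-BPS category in Theorem \ref{thm:quiver} is $\mathbb{M}(e;\gamma):=\W(\X(e);\gamma)$, with $w=0$ and $r=0$. For $\theta=0$ this agrees with the definition by generating vector bundles used in \cite{PT3,PTq}, see \cite[Lemma 2.9]{HLS}.

From now on, $\lambda$ denotes a cocharacter with $\lambda\succeq0$ and $U^\lambda\neq\emptyset$. Then $\sS^{\lambda<0}=\sT^{\lambda<0}$. Let $\sigma_\lambda$ be the rational character $(\lambda,-)$ of $L$, and put
\[
\delta_\lambda:=\delta|_{\Y^\lambda}-\sigma_\lambda+\tfrac12\det\sT^{\lambda<0}.
\]
Define $h^\lambda$ and $f^\lambda_\G$ for $\G\in\MF(\Y^\lambda,w)$ as above, using $\sS^\lambda$ and $\delta_\lambda$. We set
\begin{align*}
\W_\lambda&:=\W(\Y^\lambda;\delta_\lambda)=\{\G\mid f_\G^\lambda\leq0\},\\
\mathbb{H}_\lambda&:=\{\G\mid f^\lambda_\G(y,\nu)\leq0\text{ whenever $\nu$ has non-negative weights on }V^\lambda\}.
\end{align*}
Let $y\in U^\lambda$ and let $\nu$ be a cocharacter of $L_y$. We omit $y$ from the notation. Self-duality of $\sS$ and \eqref{dual} give, for $0<\epsilon\ll1$,
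\begin{equation}\label{hident}
h^\lambda(\nu)-\tfrac12\la\nu,\sT^{\lambda<0}\ra=h(\nu)-\la\nu,\sT^{\lambda<0}\ra_+=\frac{h(\lambda+\epsilon\nu)-h(\lambda)}{\epsilon}.
\end{equation}
Let $k_\lambda:=\la\lambda,\delta_\lambda\ra$, a locally constant function on $Y^\lambda$. Taking $\nu=\pm\lambda$ shows that the objects of $\mathbb{H}_\lambda$ have pure $\lambda$-weight $k_\lambda$. Further,
\begin{equation}\label{fk}
f_\F(y,\lambda)=\|\lambda\|^2+k_\lambda-\wt_\lambda(\F_y).
\end{equation}
We denote by $\F_{[\lambda]}$ the summand of $\F|_{\Y^\lambda}$ of $\lambda$-weight $k_\lambda$.

Finally, we define two larger windows in $\MF(\Y,w)$:
\begin{align*}
\mathbb{V}^\infty&:=\{\F\mid f_\F(y,\nu)\leq0\text{ for }\nu\preceq0\},\\
\mathbb{V}&:=\{\F\in\mathbb{V}^\infty\mid f_\F(y,\nu)\leq\la\nu,m\ra\text{ for }\nu\succeq0\}.
\end{align*}

\subsection{Hall products}
The immersion $\iota$ need not be closed, so the Hall product requires some care. Let $Y'\subset Y$ be the complement of the boundary of $Y^{\lambda\geq0}$. For $\G\in\MF(\Y^\lambda,w)$, the object $\iota_*q^*\G\in\MF(Y'/P,w)$ is supported on $U^{\lambda\geq0}$, which is closed in $Y$. It therefore extends by zero to $Y/P$. Pushing forward along the proper map $Y/P\to Y/G$ defines
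\[
\Psi_\lambda\colon\MF(\Y^\lambda,w)\to\MF(\Y,w),\qquad
\Hom(\F,\Psi_\lambda\G)=\Hom_{Y^{\lambda\geq0}/P}(\iota^*\F,q^*\G).
\]
If $\lambda\neq0$, then $\Psi_\lambda\G$ is supported on $Z^-$.

\begin{lemma}\label{lem:adj}
Suppose that $\G$ has pure weight $k_\lambda$ and that $f_\F(y,\lambda)\leq\|\lambda\|^2$ for all $y\in U^\lambda$. Then restriction gives $\Hom(\F,\Psi_\lambda\G)\cong\Hom(\F_{[\lambda]},\G)$. This is zero if the inequalities are all strict.
\end{lemma}
\begin{proof}
Let $\mathcal{H}=\mathcal{H}om(\iota^*\F,q^*\G)$. The left side is the cohomology on $\Y^\lambda$ of the $\lambda$-weight zero part of the Chevalley--Eilenberg complex $q_*\mathcal{H}\otimes\bigwedge(\g^{\lambda>0})^\vee$. That part has a finite filtration whose graded pieces are the weight zero parts of
\[
\mathcal{H}|_{Y^\lambda}\otimes\Sym^i(TY^{\lambda>0})^\vee\otimes\textstyle\bigwedge^j(\g^{\lambda>0})^\vee .
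\]
By \eqref{fk}, the weights of $\mathcal{H}|_{Y^\lambda}$ are non-positive, so only $i=j=0$ contributes. If the inequalities are strict, then $\F_{[\lambda]}=0$.
\end{proof}

\section{The categorical wall-crossing formula}

In this section we prove the following theorem and deduce Theorem \ref{thm:quiver}.

\begin{thm}\label{thm:general}
Suppose that Assumption \ref{ass} holds, that all $r_i\geq0$, and that $\delta$ is generic. Let $m_i=r_i+\varepsilon>0$, with $\varepsilon\geq0$ rational and sufficiently small. Then $\W(\Y;\delta)\simeq\MF(\Y^-,w)$, and the functors $\Psi_\lambda$ followed by restriction give a semiorthogonal decomposition
\[
\MF(\Y^+,w)=\big\la\W(\Y^\lambda;\delta_\lambda)\ \big|\ 0\preceq\lambda\preceq1\big\ra .
\]
Here $\lambda$ is taken up to conjugacy, and the order is by decreasing $\|\lambda\|$.
\end{thm}

Until Subsection \ref{sub:proofs}, the data $r$, $\delta$ and $m>0$ are arbitrary.

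\subsection{Weight decompositions}
Let $x\in U$ have closed orbit. Let $T\subset G_x=\prod GL(W_j)$ be a maximal torus, and write $(\nu_a)$ for the weights on $\bigoplus W_j$ of a cocharacter $\nu$ of $T$. A \emph{chamber} is a closed chamber of the arrangement of hyperplanes $\nu_a=\nu_b$ and $\nu_a=0$.

\begin{lemma}\label{lem:subadd}
If $\nu$ and $\nu'$ lie in one chamber, then $f_\F(x,\nu+\nu')\leq f_\F(x,\nu)+f_\F(x,\nu')$.
\end{lemma}
\begin{proof}
The Hessian of $w$ is non-degenerate on $K=T_xY/T_xU$. We have $\sS_x=K+\sS'$, where $\sS'=T_xU/\g x-\g_x-\sum r_iV_i$. By Assumption \ref{ass}, the function $\la\nu,\sS'\ra_+$ is linear on each chamber.

The weights of $K$ are arbitrary, but they cancel against a factor of $\F_x$ by the usual Clifford action \cite{BEH}. Indeed, let $D$ be the differential of a factorization in a local trivialization. Differentiating $D^2=w$ twice at $x$ shows that $\partial_vD$ acts on $\F_x$ for $v\in T_xY$, with square $\frac12\partial_v^2w$. This action is natural in $\F$, so it is equivariant and passes to direct summands. Lift the moving part of $K$ equivariantly to $T_xY$, and write it as $A\oplus A^\vee$ with $A$ and $A^\vee$ isotropic and $T$-stable. Its Clifford algebra is $\mathrm{End}(\bigwedge A^\vee)$. Hence $\F_x\cong\bigwedge A^\vee\otimes H$ for a $T$-representation $H$. By \eqref{dual},
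\[
f_\F(x,\nu)=-\wt_\nu(H)-\tfrac12\la\nu,\sS'\ra_++\tfrac12\la\nu,A\ra+\la\nu,\delta\ra .
\]
The first term is subadditive, and the others are linear on each chamber.
\end{proof}

We apply the lemma to level set decompositions, which also appear in \cite[Lemma 3.1]{Ch}. Every $\nu$ is a non-negative combination of projectors and negatives of projectors which lie in one chamber with $\nu$. In particular $\nu=\nu^++\nu^-$ in one chamber, where $\nu^+_a=\max(\nu_a,0)$.

\subsection{Weight comparison}

\begin{prop}\label{prop:estimate}
Let $\G\in\mathbb{H}_\lambda$ and $\F=\Psi_\lambda\G$.
\begin{enumerate}[(i)]
\item Let $\nu$ fix a point $x$ of the support of $\F$. Suppose that $\nu\succeq0$ or that $\G\in\W_\lambda$. Then $f_\F(x,\nu)\leq(\lambda,\nu')$ for some conjugate $\nu'$ of $\nu$ which lies in $L$ and fixes a point of $U^\lambda$.
\item The counit induces an isomorphism $\F_{[\lambda]}\to\G$.
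\end{enumerate}
\end{prop}
\begin{proof}
By base change, $\F_x=H^*(G/P,\mathcal{K})$. Here $\mathcal{K}$ is a $G_x$-equivariant two-periodic perfect complex whose fiber at $gP$ is the fiber of $\iota_*q^*\G$ at $g^{-1}x$.

Stratify $G/P$ by the repelling sets $C_F$ of the components $F$ of the $\nu$-fixed locus. Then $R\Gamma(\mathcal{K})$ is an iterated extension of the local cohomology complexes $R\Gamma_{C_F}(\mathcal{K})$. Let $N^\pm$ be the positive and negative parts of the normal bundle of $F$. Filter by powers of the ideals of $C_F$ and of $F\subset C_F$. Each weight space of $R\Gamma_{C_F}(\mathcal{K})$ is then a finite extension of shifts of the corresponding weight spaces of
\begin{equation}\label{BB}
R\Gamma\big(F,\ \mathcal{K}|_F\otimes\det N^+\otimes\Sym^iN^+\otimes\Sym^j(N^-)^\vee\big),\qquad i,j\geq0 .
\end{equation}
So any weight $k$ contributed by $F$ satisfies $k\geq\wt_\nu(\mathcal{K}_z)+\la\nu,N^+\ra$ for some $z\in F$ with $\mathcal{K}_z\neq0$.

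Write $z=gP$, with $g$ chosen so that $\nu'=g^{-1}\nu g$ lies in $L$. Then $g^{-1}x\in U^{\lambda\geq0}$, and its limit $y\in U^\lambda$ lies in the same component of $Y^{\nu'}$. We have $\la\nu,N^+\ra=\la\nu',\g^{\lambda<0}\ra_+$. By the Koszul resolution for $\iota$, the $\nu$-weights of $\mathcal{K}_z$ are among the $\nu'$-weights of $\G_y\otimes\bigwedge(T_yY^{\lambda<0})^\vee$. Therefore
\[
-k\leq-\wt_{\nu'}(\G_y)+\la\nu',\sT_y^{\lambda<0}\ra_+ .
\]
By \eqref{hident}, this gives
\begin{equation}\label{contribution}
-k-h(x,\nu)+\la\nu,\delta_x\ra\leq f^\lambda_\G(y,\nu')+(\lambda,\nu')\leq(\lambda,\nu'),
\end{equation}
which proves (i).

For (ii), take $x\in U^\lambda$ and $\nu=\lambda$. If $z\neq P$, then $\nu'\neq\lambda$ has the same norm as $\lambda$, so $(\lambda,\nu')<\|\lambda\|^2$. By \eqref{contribution}, such points only contribute weights $k>k_\lambda$. The point $z=P$ is an isolated fixed point with $N^+=0$. The weights of $\mathcal{K}_P$ are at least $k_\lambda$, and its part of weight $k_\lambda$ maps isomorphically to $\G_x$. By \eqref{BB}, the counit $\F_x\to\mathcal{K}_P\to\G_x$ is thus an isomorphism in weight $k_\lambda$. As $x$ is arbitrary, (ii) follows.
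\end{proof}

\subsection{Generation}

\begin{prop}\label{prop:gen}
\begin{enumerate}[(i)]
\item The categories $\Psi_\lambda\mathbb{H}_\lambda$ for $\lambda\succeq0$ generate $\MF(\Y,w)$.
\item The categories $\Psi_\lambda\W_\lambda$ for $\lambda\succeq0$ lie in $\mathbb{V}^\infty$ and generate it.
\item The categories $\Psi_\lambda\W_\lambda$ for $0\preceq\lambda\preceq1$ lie in $\mathbb{V}$ and generate it.
\end{enumerate}
\end{prop}
\begin{proof}
(i) For $\F\notin\mathbb{H}_0$, consider the positive number
\[
\Theta(\F):=\sup_{y\in U,\ \nu\succeq0}\Big(f_\F(y,\nu)-\tfrac12\|\nu\|^2\Big).
\]
We may restrict $\nu$ to a fixed maximal torus of $G$. This torus has finitely many stabilizers on $Y$, each with finitely many fixed components. So $\Theta(\F)$ is the largest of the maxima of finitely many functions
\[
\nu\mapsto-\la\nu,\alpha\ra+l(\nu)-\tfrac12\|\nu\|^2
\]
on rational polyhedral cones, on whose spans the form is positive definite. Here $\alpha$ is an integral weight. The cone and the rational linear function $l$ belong to a finite list independent of $\F$. Each maximum is attained at the critical point of the function on the span of a face, so it is attained in a lattice independent of $\F$. It follows that the values of $\Theta$ lie in a set with only finitely many elements below any bound, and that $\F$ has finitely many conjugacy classes of maximizers. We use induction on $\Theta(\F)$, and then on the number of these classes.

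Let $\lambda$ be a maximizer. Varying its length shows that $\Theta(\F)=\frac12\|\lambda\|^2$. Thus $f_\F(y,\lambda)\leq\|\lambda\|^2$ on $U^\lambda$, with equality exactly on the support of $\G:=\F_{[\lambda]}$. Let $y$ be in this support and let $\nu$ be a cocharacter of $L_y$. By \eqref{hident}, for $0<\epsilon\ll1$ we have
\begin{equation}\label{variation}
f_\F(y,\lambda+\epsilon\nu)-\tfrac12\|\lambda+\epsilon\nu\|^2=\Theta(\F)+\epsilon f^\lambda_\G(y,\nu)-\tfrac12\epsilon^2\|\nu\|^2 .
\end{equation}
If $\nu$ has non-negative weights on $V^\lambda$, then $\lambda+\epsilon\nu\succeq0$, so $f^\lambda_\G(y,\nu)\leq0$. Hence $\G\in\mathbb{H}_\lambda$.

By Lemma \ref{lem:adj}, the identity of $\G$ gives a triangle
\[
\F'\to\F\to\Psi_\lambda\G .
\]
Proposition \ref{prop:estimate}(ii) shows that $\F'_{[\lambda]}=0$. For $\nu\succeq0$, Proposition \ref{prop:estimate}(i) gives
\[
f_{\Psi_\lambda\G}(x,\nu)-\tfrac12\|\nu\|^2\leq\tfrac12\|\lambda\|^2-\tfrac12\|\lambda-\nu'\|^2 .
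\]
Since $f_{\F'}\leq\max(f_\F,f_{\Psi_\lambda\G})$, the function $f_{\F'}-\frac12\|\cdot\|^2$ is at most $\Theta(\F)$. It can attain this value only at maximizers for $\F$ which are not conjugate to $\lambda$. So either $\F'\in\mathbb{H}_0$ or the induction hypothesis applies to $\F'$.

(ii) and (iii). The containments follow from Proposition \ref{prop:estimate}(i). Indeed, $(\lambda,\nu')\leq0$ if $\nu'\preceq0$, and $(\lambda,\nu')\leq\la\nu',m\ra$ if $\nu'\succeq0$ and $\lambda\preceq1$.

Let $\F\in\mathbb{V}^\infty$. Given $(y,\nu)$, choose $x$ as in Lemma \ref{lem:special}. By Lemma \ref{lem:subadd},
\[
f_\F(y,\nu)\leq f_\F(x,\nu^+)+f_\F(x,\nu^-)\leq f_\F(x,\nu^+),\qquad\|\nu^+\|\leq\|\nu\| .
\]
Thus $\mathbb{V}^\infty\cap\mathbb{H}_0=\W_0$. Moreover, the cocharacter $\lambda$ in the proof of (i) is a maximizer among all cocharacters. Then \eqref{variation} shows that $\G\in\W_\lambda$, so the induction stays inside $\mathbb{V}^\infty$. This proves (ii).

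For (iii), it remains to show that $\lambda\preceq1$ if $\F\in\mathbb{V}$. By Lemma \ref{lem:special}, the maximum is attained at a pair $(x,\lambda)$ where $x$ has closed orbit. Let $\lambda_1>0$ be the largest weight of $\lambda$ on $V$, and let $\tau$ be the projector in $G_x$ onto its eigenspace. For small $\epsilon$, the cocharacters $\lambda-\epsilon\tau$ and $\tau$ lie in one chamber. Maximality and Lemma \ref{lem:subadd} give
\[
\epsilon\lambda_1\la\tau,m\ra-\tfrac12\epsilon^2\|\tau\|^2\leq f_\F(x,\lambda)-f_\F(x,\lambda-\epsilon\tau)\leq\epsilon f_\F(x,\tau)\leq\epsilon\la\tau,m\ra .
\]
Hence $\lambda_1\leq1$.
\end{proof}

\subsection{Orthogonality}

\begin{prop}\label{prop:orth}
The functor $\Psi_\lambda$ is fully faithful on $\mathbb{H}_\lambda$. If $\mu\succeq0$ is not conjugate to $\lambda$ and $\|\mu\|\leq\|\lambda\|$, then $\Hom(\Psi_\mu\mathbb{H}_\mu,\Psi_\lambda\mathbb{H}_\lambda)=0$.
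\end{prop}
\begin{proof}
For $\F\in\Psi_\mu\mathbb{H}_\mu$, Proposition \ref{prop:estimate}(i) bounds $f_\F(y,\lambda)$ by $(\mu,\lambda')$ for a conjugate $\lambda'$ of $\lambda$. Under the hypotheses on $\mu$ this is less than $\|\lambda\|^2$, so Lemma \ref{lem:adj} gives the vanishing. For $\mu=\lambda$ it is at most $\|\lambda\|^2$, and full faithfulness follows from Lemma \ref{lem:adj} and Proposition \ref{prop:estimate}(ii).
\end{proof}

\subsection{Window equivalences}\label{sub:equiv}
The duality $\F\mapsto\F^\vee$ replaces $(w,\delta)$ by $(-w,-\delta)$ and $f_\F(y,\nu)$ by $f_\F(y,-\nu)$. So it takes $\mathbb{H}_0$ to the category $\mathbb{V}^\infty$ for the dual data. Proposition \ref{prop:gen}(i), the dual of Proposition \ref{prop:gen}(ii), and Proposition \ref{prop:orth} now give
\begin{equation}\label{three}
\MF(\Y,w)=\la\mathcal{A},\mathbb{H}_0\ra=\la\mathcal{A},\W(\Y;\delta),\mathcal{B}\ra .
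\end{equation}
Here $\mathcal{A}$ is generated by the $\Psi_\lambda\mathbb{H}_\lambda$ with $\lambda\neq0$. The category $\mathcal{B}$ is generated by the duals of the $\Psi_\lambda\W_\lambda$ with $\lambda\neq0$, formed for the dual data. Both are supported on $Z^-$.

\begin{prop}\label{prop:window}
If $\delta$ is generic, then restriction $\W(\Y;\delta)\to\MF(\Y^-,w)$ is an equivalence.
\end{prop}
\begin{proof}
By \eqref{three}, it is enough to show that no non-zero $\F\in\W(\Y;\delta)$ is supported on $Z^-$. Suppose that there is one, and let $\Sigma$ be its reduced support.

Choose a slice \eqref{slice} at a point $x\in\Sigma$ with closed orbit, and let $\Sigma'\subset R_x$ be the preimage of $\Sigma$. For $y\in R_x$, let $y^\circ$ be the largest subrepresentation which vanishes at the framing vertex. The function $\dim y^\circ$ is upper semicontinuous. Choose $y\in\Sigma'$ where it takes its minimum $e>0$. Passing to a limit, we may assume that $y=y^\circ\oplus y/y^\circ$. Let $\tau$ be the projector onto $y^\circ$.

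Consider the smooth variety of pairs consisting of a point of $R_x$ and an $e$-dimensional subrepresentation vanishing at the framing vertex. It is proper over $R_x$. Over the open set of points $z$ with $\dim z^\circ\leq e$, it is injective, and it is unramified because $\Hom(z^\circ,z/z^\circ)=0$. So it is a closed subvariety there, and it contains $\Sigma'$ near $y$. Its tangent space at $y$ is $\g_xy+R_x^{\tau\geq0}$. Writing $y$ also for the image in $Y$, we conclude that
\[
T_y\Sigma/\g y\cong T_y\Sigma'/\g_xy
\]
has no negative $\tau$-weights.

By the Bia\l ynicki-Birula theorem, the repelling set of $y$ in $Y$ is equivariantly isomorphic to $T_yY^{\tau<0}$. Let $N$ be a graded complement to $(\g y)^{\tau<0}$ in this space. Then $N\cap T_y\Sigma=0$, so $y$ is isolated in $N\cap\Sigma$. As $N\cap\Sigma$ is $\tau$-invariant, it equals $\{y\}$.

The function $w$ vanishes on $N$, and $\OO(N)$ is positively graded. So $\F|_N$ is a two-periodic complex with minimal model $\OO(N)\otimes\F_y$, and its cohomology $H$ has finite length. Let $k_0$ and $k_1$ be the smallest and largest weights of $\F_y$. By minimality, $k_0$ occurs in $H$. By local duality, the dual complex $\OO(N)\otimes\F_y^\vee$ has cohomology $H^\vee\otimes\det N$, and all its weights are at least $-k_1$. Since $\sT_y^{\tau<0}=N-\g_y^{\tau<0}$, we obtain
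\[
k_1-k_0\geq-\la\tau,N\ra\geq-\la\tau,\sT_y^{\tau<0}\ra=2h(y,\tau).
\]
The window condition then forces $k_0$ and $k_1$ to be the two numbers $\la\tau,\delta_y\ra\mp h(y,\tau)$. So $2\la\tau,\delta_y\ra=k_0+k_1\in\Z$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:product}
Let $(\Y_1,w_1)$ and $(\Y_2,w_2)$ satisfy Assumption \ref{ass}, and suppose that $\MF(\Y_1\times\Y_2,w_1+w_2)=\MF(\Y_1,w_1)\boxtimes\MF(\Y_2,w_2)$. Then
\[
\W(\Y_1\times\Y_2;\delta_1+\delta_2)=\W(\Y_1;\delta_1)\boxtimes\W(\Y_2;\delta_2).
\]
\end{lemma}
\begin{proof}
The inclusion $\supset$ holds because $f$ is additive on exterior products. Conversely, let $\F$ be in the left side, and tensor \eqref{three} for $\Y_1$ with $\MF(\Y_2,w_2)$. Lemma \ref{lem:adj} for the cocharacters $(\lambda,0)$ shows that there are no morphisms from $\F$ to $\mathcal{A}\boxtimes\MF(\Y_2,w_2)$. Dually, there are none from $\mathcal{B}\boxtimes\MF(\Y_2,w_2)$ to $\F$. So $\F$ lies in the middle summand. Now repeat the argument for $\Y_2$.
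\end{proof}

We check the hypothesis of this lemma using \cite[Corollary 4.2.3]{DG}: for derived stacks of finite type with affine stabilizers,
\begin{equation}\label{kunneth}
D^b(\M_1\times\M_2)=D^b(\M_1)\boxtimes D^b(\M_2).
\end{equation}

\subsection{Proofs of the theorems}\label{sub:proofs}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The first claim is Proposition \ref{prop:window}. By Propositions \ref{prop:gen}(iii) and \ref{prop:orth}, it remains to show that restriction gives $\mathbb{V}\simeq\MF(\Y^+,w)$.

Replace $(V_i,r_i,\delta)$ by $(V_i^\vee,-r_i,\delta-r/2)$. This replaces $\sS$ by $\sS+\sum r_i(V_i+V_i^\vee)$, preserves Assumption \ref{ass}, and exchanges $Z^+$ with $Z^-$. It also preserves genericity, because $\la\tau,r\ra=\la\tau,\sT\ra\in\Z$ for a projector $\tau$. By Proposition \ref{prop:window} and \eqref{dual}, restriction identifies $\MF(\Y^+,w)$ with
\[
\W^+:=\Big\{\F\ \Big|\ f_\F(y,\nu)\leq\sum_ir_i\la\nu,V_i\ra_+\text{ for all }(y,\nu)\Big\}.
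\]
By Lemmas \ref{lem:special} and \ref{lem:subadd}, membership in $\W^+$ or in $\mathbb{V}$ can be tested on the pairs $(x,\pm\tau)$, where $x$ has closed orbit and $\tau$ is a projector. Both categories require $f_\F(x,-\tau)\leq0$. The remaining conditions are, respectively,
\[
f_\F(x,\tau)-\la\tau,r\ra\leq0,\qquad f_\F(x,\tau)-\la\tau,r\ra\leq\varepsilon\la\tau,V\ra .
\]
The denominator of the left side is bounded in terms of $\delta$ and $r$, and $\la\tau,V\ra\leq\dim V$. So $\mathbb{V}=\W^+$ for small $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quiver}]
Take $\Y=\X(1,d)$ and $w=0$, and let $V_i$ be the vector space at the vertex $i\in Q_0$. By \cite{Ki}, there is a good moduli space, and the closed points are the polystable representations
\[
x=R_0\oplus\bigoplus_jW_j\otimes R_j .
\]
Here $R_0$ has dimension $(1,d_0)$ and $R_j$ has dimension $e_j\in\Lambda$. Conditions (a) and (b) of Assumption \ref{ass} hold, since $T_xY/\g x=\mathrm{Ext}^1(x,x)$.

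In $\sT_x$, the representation $\Hom(W_j,W_k)$ has multiplicity $-\chi(e_j,e_k)$, which is symmetric in $j$ and $k$. The multiplicity of $W_j$ exceeds that of $W_j^\vee$ by
\[
(a-b)\cdot e_j+\chi(e_j,d_0)-\chi(d_0,e_j)=r\cdot e_j,
\]
because $d-d_0$ is a sum of elements of $\Lambda$. This proves (c). The same argument applies to each $\X(1,d')$ with the same $r$, and to each $\X(e)$ with $r=0$.

Cocharacters with semistable limits correspond to filtrations by subrepresentations on which $\theta$ vanishes. So $\Y^+=I(d)$ and $\Y^-=P(d)$. The image of a projector has dimension in $\Lambda$, so $\delta$ is generic.

Let $\lambda$ have non-zero weights $\lambda_1>\cdots>\lambda_k$, with eigenspaces of dimensions $d_1,\ldots,d_k$. Then $\Y^\lambda=\prod_j\X(d_j)\times\X(1,d')$. The class $\sT^{\lambda<0}$ consists of the maps from an earlier block to a later one, the framed block being last. Taking its determinant, we see that the component of $\delta_\lambda$ on $G(d_j)$ is \eqref{gamma}. The component on $G(d')$ lies in $\delta+\frac12\Z^{Q_0}$, so it is generic. Lemma \ref{lem:product} and Proposition \ref{prop:window} give
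\[
\W_\lambda\simeq\big(\boxtimes_j\mathbb{M}(d_j;\gamma_j)\big)\boxtimes D^b(P(d')).
\]
Since $\|\lambda\|^2=\sum_j\lambda_j^2\,m\cdot d_j$, the result follows from Theorem \ref{thm:general}.
\end{proof}

\section{The categorical DT/PT correspondence for local surfaces}\label{sec:surface}

We now prove Theorem \ref{thm:surface}. The first task is to write the DT and PT categories globally as categories of matrix factorizations.

\subsection{Global Koszul presentations}
A \emph{presentation} of a derived stack $\M$ is an equivalence $\M\simeq s^{-1}(0)/G$. Here $G$ is connected reductive, $B$ is a smooth quasi-affine $G$-scheme, $E$ is a representation, and $s^{-1}(0)$ is the derived zero locus of an equivariant map $s\colon B\to E$.

\begin{prop}\label{prop:presentation}
Let $M$ be a quasi-smooth derived $G$-scheme of finite type whose classical truncation is quasi-affine. Then $M/G$ has a presentation with group $G$.
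\end{prop}

We construct $B$ as the total space of a deformation of $M$. The obstructions are removed by working deep inside the ideal of the boundary, as in the approximation method of Tougeron and Elkik \cite{El}.

\begin{proof}
Let $c$ bound $\dim\pi_1(\LL_M|_x)$ for $x\in M$. Then $\pi_i\OO_M=0$ for $i>c$. Put $n=c+3$. All choices below are equivariant, which is possible because $G$ is reductive.

\emph{Step 1: a finite model.} Let $u$ be a function on $M^{\mathrm{cl}}$ with affine non-vanishing locus. The obstruction to lifting it through one stage of the Postnikov tower of $\OO_M$ is given by a derivation with values in a higher cohomology group. Each element of that group is killed by a power of $u$. As the tower is finite, a power of $u$ lifts to $M$. It follows that finitely many global functions give an immersion of $M$ into a representation $\bar A$. Choose an invariant open $A\subset\bar A$ in which $M$ is closed.

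The $\OO(\bar A)$-algebra $\Gamma=\tau_{\geq0}R\Gamma(M,\OO_M)$ restricts to $\OO_M$ over $A$. Starting from $R_0=\OO(\bar A)$, we construct commutative dg-algebras $R_k\to\Gamma$ whose cones are $(k+1)$-connective over $A$. The module $\pi_k$ of the cone of $R_{k-1}\to\Gamma$ is coherent over $A$. Choose a finite dimensional subrepresentation which generates it there, and adjoin it freely in homological degree $k$ to obtain $R_k$. Put $(R,\partial):=R_n$. Over $A$ we have $\pi_iR=\pi_i\OO_M$ for $i<n$.

\emph{Step 2: a formal deformation.} Let $\mathfrak{d}=\Hom_R(\LL_{R/\bar A},R)$ be the dg Lie algebra of $\OO(\bar A)$-linear derivations of $R$. Each $\mathfrak{d}^j$ is a finite $\OO(\bar A)$-module.

For $x\in M$, the complex $\LL_{R/\bar A}|_x$ is concentrated in homological degrees at most $n$, and it agrees with $\LL_{M/A}|_x=N_x^\vee[1]$ in degrees below $n$. So near $x$ there is a triangle
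\[
R^{\oplus k}[-n]\to\mathfrak{d}\to R\otimes N_x[-1].
\]
Since $\pi_{n-2}R=0$ over $A$, we find that $H^2(\mathfrak{d})|_A=0$ and that $H^1(\mathfrak{d})\to N_x$ is surjective.

Let $\mathfrak{b}$ be the ideal of $\bar A\setminus A$. A power of $\mathfrak{b}$ kills $H^2(\mathfrak{d})$. By the Artin--Rees lemma, for $p\gg0$ every cocycle in $\mathfrak{b}^{2p}\mathfrak{d}^2$ is the boundary of an element of $\mathfrak{b}^p\mathfrak{d}^1$.

Choose a finite dimensional subrepresentation $E$ which generates the module $\mathfrak{b}^pZ^1(\mathfrak{d})$. Then $E\to N_x$ is surjective for all $x\in M$. Let $\eta_1\in(E^\vee\otimes\mathfrak{b}^p\mathfrak{d}^1)^G$ be the tautological element. We solve successively
\[
[\partial,\eta_j]=-\tfrac12\sum_{0<i<j}[\eta_i,\eta_{j-i}],\qquad\eta_j\in(\Sym^jE^\vee\otimes\mathfrak{b}^p\mathfrak{d}^1)^G .
\]
This is possible because the right side is a cocycle by the Jacobi identity, and has coefficients in $\mathfrak{b}^{2p}\mathfrak{d}^2$. The sum $\widehat\eta=\sum\eta_j$ satisfies $(\partial+\widehat\eta)^2=0$.

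\emph{Step 3: algebraization.} Let $C=\OO(\bar A\times E)^G$, graded by the degree along $E$, and let $C_+$ be its ideal of positive degree. The modules $D^j=(\OO(E)\otimes\mathfrak{d}^j)^G$ are finite over $C$, and $\widehat\eta$ lies in the $C_+$-adic completion of $D^1$. So $(\partial+\eta)^2=0$ is a finite system of polynomial equations over $C$ with a solution in the completion.

By Artin--Popescu approximation \cite[Tag 0AH5]{St}, such a solution can be approximated to any order in the henselization of $(C,C_+)$. So there are an \'etale $C$-algebra $C'$ with $C'/C_+C'=C/C_+$ and a solution $\eta\in D^1\otimes_CC'$ congruent to $\widehat\eta$ modulo $C_+^2$. Put
\[
\widetilde R:=\big((R\otimes\OO(E))\otimes_CC',\ \partial+\eta\big).
\]
This is an equivariant dg-algebra over $\OO(E)$ with derived fiber $R$ at $0$.

For $x\in M$, consider the triangle $E^\vee\to\LL_{\widetilde R}|_x\to\LL_R|_x$. Its connecting map $\pi_1(\LL_R|_x)\subset N_x^\vee\to E^\vee$ is given by $\eta_1$, so it is injective. Hence $\pi_i(\LL_{\widetilde R}|_x)=0$ for $0<i<n$. It follows that $\pi_0\widetilde R$ is smooth at $x$, and that the cone of $\widetilde R\to\pi_0\widetilde R$ is $(n+1)$-connective near $x$.

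Let $B$ be the smooth locus of the part of $\Spec\pi_0\widetilde R$ over $A$, with its map $s\colon B\to E$. By base change, the cone of $R\to\OO_{s^{-1}(0)}$ is $(n+1)$-connective over $A$. So $s^{-1}(0)$ has the same truncation and the same spaces $\pi_1(\LL|_x)$ as $M$. Being quasi-smooth, it satisfies $\pi_i\OO_{s^{-1}(0)}=0$ for $i>c$. Therefore $\OO_{s^{-1}(0)}\simeq\tau_{\leq c}R|_A\simeq\OO_M$, equivariantly.
\end{proof}

\subsection{Weights and the Koszul equivalence}
Given a presentation, let $w(b,\xi)=\la s(b),\xi\ra$ on $B\times E^\vee$, with $E^\vee$ in degree two. Then $\mathrm{Crit}(w)/G$ is the truncation $\mathcal{N}$ of the $(-1)$-shifted cotangent stack of $\M$. There is a Koszul equivalence
\[
\Phi\colon D^b(\M)\xrightarrow{\sim}\MF((B\times E^\vee)/G,w),\qquad
\Phi(\F)=(\F\otimes_{\OO_B}\OO_{B\times E^\vee},\,d_\F+\xi),
\]
which takes singular support to support, see \cite{Hi} and \cite[Theorem 2.3.3, Proposition 2.3.9]{T}. Let $U/G\subset\mathcal{N}$ be open and conical, and put
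\begin{equation}\label{Y}
Y:=(B\times E^\vee)\setminus(\mathrm{Crit}(w)\setminus U).
\end{equation}
Then $\MF(\Y,w)$ is the quotient of $D^b(\M)$ by the objects with singular support outside $U/G$. In particular, it does not depend on the presentation. By \eqref{kunneth}, exterior products generate the category of a product of two such stacks $\Y$. The K\"unneth formula for morphisms then gives the hypothesis of Lemma \ref{lem:product}.

The next lemma is a version of the regularization of weights in \cite{PTlim}.

\begin{lemma}\label{lem:intrinsic}
For an object $\F$ of this quotient, a point $x$ of $U/G$ and a cocharacter $\nu$ of $\mathrm{Aut}(x)$, the number
\[
\omega_\F(x,\nu):=\wt_\nu(\Phi(\F)_x)+\la\nu,E\ra_+
\]
does not depend on the presentation.
\end{lemma}
\begin{proof}
We may assume that $\nu$ is integral. Write $x=(b,\xi)$ with $\xi\in\pi_1(\LL_\M|_b)$. For a $\C^*$-representation $E$, let $\mathfrak{P}_E=\Spec\Sym(E^\vee[1])$. Consider quasi-smooth maps $\mathfrak{P}_E\to\M$ at $b$ which are equivariant with respect to $\nu$. For such a map, $\xi$ has an image in $E^\vee$. Let $H_E$ be the cohomology of $(\F|_{\mathfrak{P}_E},d+\xi)$, computed with a finite dimensional model. A presentation gives such a map, from the derived fiber of $s^{-1}(0)\to B$ at $b$, and then $H_E=\Phi(\F)_x$.

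Given two such maps, $\mathfrak{P}_{E_1}\times_\M\mathfrak{P}_{E_2}$ is an affine quasi-smooth derived $\C^*$-scheme with a distinguished fixed point. An equivariant Koszul chart at this point gives a third map $\mathfrak{P}_{E_3}\to\M$, which factors through quasi-smooth maps $\mathfrak{P}_{E_3}\to\mathfrak{P}_{E_i}$. These are induced by surjections $E_3\to E_i$, say with kernels $K_i$. Thus $H_{E_3}\cong H_{E_i}\otimes\bigwedge K_i^\vee$, naturally in $\F$, and so also for direct summands. Since $\wt_\nu(\bigwedge K_i^\vee)=-\la\nu,K_i\ra_+$, the claim follows.
\end{proof}

\subsection{Moduli stacks of pairs}
We recall the following from \cite[Chapter 4]{T}, see also \cite[Subsection 1.3]{PT3}. The derived stack $\M_S^\dagger(\beta,n)$ of pairs $\OO_S\to F$, with $F$ of dimension at most one and class $(\beta,n)$, is quasi-smooth. Its tangent complex fits in a triangle
\begin{equation}\label{tangent}
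R\Gamma(F)\to\mathbb{T}_{\M^\dagger_S}\to R\Hom_S(F,F)[1].
\end{equation}
Its stack $\mathcal{N}$ contains, as a conical open substack, the stack $\mathcal{T}_X(\beta,n)$ of pairs $\OO_X\to F$ with $F$ compactly supported and with cokernel of dimension at most zero. The map to $\M_S^\dagger(\beta,n)$ is the pushforward to $S$. The stack $\mathcal{T}_X(\beta,n)$ is of finite type and has a good moduli space. Its closed points are
\begin{equation}\label{closed}
(\OO_X\to\OO_C)\oplus\Big(0\to\bigoplus_jW_j\otimes\OO_{x_j}\Big),
\end{equation}
with $C$ a Cohen--Macaulay curve and the points $x_j\in X$ distinct.

Fix a very ample $\OO_S(1)$ and $l\gg0$. Let $\M(\beta,n)\subset\M^\dagger_S(\beta,n)$ be the open substack where $F$ is $l$-regular. It is of finite type and contains the image of $\mathcal{T}_X(\beta,n)$. By definition, $\mathcal{DT}_X(\beta,n)$ (resp.~$\mathcal{PT}_X(\beta,n)$) is the singular support quotient of $D^b(\M(\beta,n))$ attached to the locus in $\mathcal{T}_X(\beta,n)$ where the section is surjective (resp.~where $F$ is pure).

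Choose a basis of $V=H^0(F(l))$ and a trivialization of $\det H^0(F(l'))$ for $l'\gg l$. This writes $\M(\beta,n)$ as $M/G$ with $G=GL(V)\times\C^*$. The scheme $M^{\mathrm{cl}}$ is affine over the $\C^*$-torsor of an ample line bundle on an open subset of a Quot scheme, so it is quasi-affine. Proposition \ref{prop:presentation} gives a presentation. Define $Y$ by \eqref{Y} for $U/G=\mathcal{T}_X(\beta,n)$.

The same construction applies to the derived stack $\M_S(d)$ of sheaves of length $d$ on $S$. In that case we take $U/G=\mathcal{N}$. It is the stack $\mathcal{M}_X(d)$ of sheaves of length $d$ on $X$, which also has a good moduli space.

\begin{lemma}\label{lem:check}
These data satisfy Assumption \ref{ass}, with $r=1$ for $\M(\beta,n)$ and $r=0$ for $\M_S(d)$. For any torus fixing a point of $U$, the class $\sS$ equals $E+E^\vee$ up to trivial representations.
\end{lemma}
\begin{proof}
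We treat pairs; the other case is the same, without the curve and the section. Condition (a) follows from \eqref{closed}. Let $x=(b,\xi)$. The kernel of the projection $T_xU/\g x\to H^0(\mathbb{T}_\M|_b)$ is a quotient of $H^1(\mathbb{T}_\M|_b)^\vee$. So (b) follows from \eqref{tangent}, \eqref{closed} and complete reducibility.

We have $\sT=\mathbb{T}_\M+E+E^\vee$. A torus fixing a point of $\mathcal{T}_X(\beta,n)$ acts trivially on the image of the section, so the moving part of $F$ is zero-dimensional. On $S$, the Euler pairing of a zero-dimensional sheaf with a torsion sheaf vanishes in either order. By \eqref{tangent}, the moving part of $\mathbb{T}_\M$ is thus that of $R\Gamma(F)$, which is that of $V$. This proves the last claim, and hence (c).
\end{proof}

By this lemma and \eqref{dual}, we have $h(x,\nu)=\la\nu,E\ra_+-\frac12\la\nu,E\ra$. So for a rational character $\gamma$,
\begin{equation}\label{intrinsic}
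\W\big(\Y;\gamma-\tfrac12\det E\big)=\{\F\mid\omega_\F(x,\nu)\geq\la\nu,\gamma\ra\text{ for all }(x,\nu)\}.
\end{equation}
For $\M_S(d)$ and $\gamma=\frac vd\det V$, this is the quasi-BPS category $\mathbb{T}_X(d)_v$. Indeed, by the proof of Lemma \ref{lem:intrinsic} we may compute $\omega$ in the local charts by commuting matrices, where $E=\bigoplus_j\mathfrak{gl}(W_j)$. In those charts, \eqref{intrinsic} is the defining window condition of \cite{P2,PT2}, by \cite[Lemma 2.9]{HLS}. The category is zero unless $v\in\Z$.

\subsection{Proof of the correspondence}

\begin{proof}[Proof of Theorem \ref{thm:surface}]
We apply Theorem \ref{thm:general} with $m=r=1$ and
\[
\delta=\epsilon\det V-\tfrac12\det E,\qquad\epsilon\in\Q_{>0},\quad 2\epsilon\dim V<1 .
\]
This $\delta$ is generic. A pair lies in $Z^-$ exactly when $F$ has a non-zero zero-dimensional subsheaf. It lies in $Z^+$ exactly when the section is not surjective. Hence
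\[
\MF(\Y^+,w)=\mathcal{DT}_X(\beta,n),\qquad\MF(\Y^-,w)=\mathcal{PT}_X(\beta,n).
\]

Let $0\preceq\lambda\preceq1$ fix a point of $U$. Let $\lambda_1>\cdots>\lambda_k$ be its non-zero weights on $V$, with multiplicities $d_j$, and put $n'=n-\sum d_j$. The moving part of $F$ is zero-dimensional, so the weight of $\lambda$ on $\det H^0(F(l'))$ is $\sum\lambda_jd_j$. Thus the pairs $(\lambda_j,d_j)$ determine $\lambda$ up to conjugacy.

The derived zero locus of $B^\lambda\to E^\lambda$, modulo $L$, is the stack of graded pairs of type $\lambda$. Its open and closed substack where the moving part is zero-dimensional is
\[
\M'=\prod_j\M_S(d_j)\times\M(\beta,n'),\qquad\text{and}\qquad
U^\lambda/L=\prod_j\mathcal{M}_X(d_j)\times\mathcal{T}_X(\beta,n').
\]
So $\M'$ has two presentations: one from $(B^\lambda,E^\lambda,L)$, and the product of presentations of its factors.

By Lemma \ref{lem:check}, we have $\sT^{\lambda<0}=E^{\lambda<0}+(E^{\lambda>0})^\vee$ on every torus of $L$ which fixes a point of $U^\lambda$. So $\delta_\lambda$ has the same weights as
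\[
\epsilon\det V-\sigma_\lambda-\tfrac12\det E^\lambda-\det E^{\lambda>0}.
\]
Tensoring with the line bundle $\det E^{\lambda>0}$ therefore identifies $\W_\lambda$ with the category \eqref{intrinsic} for $\M'$ and $\gamma=\epsilon\det V-\sigma_\lambda$. By Lemma \ref{lem:intrinsic}, we may compute this category in the product presentation. Lemma \ref{lem:product}, together with Proposition \ref{prop:window} for the last factor, gives
\[
\W_\lambda\simeq\big(\boxtimes_{j=1}^k\mathbb{T}_X(d_j)_{v_j}\big)\boxtimes\mathcal{PT}_X(\beta,n'),\qquad\frac{v_j}{d_j}=\epsilon-\lambda_j .
\]
This vanishes unless all $v_j$ are integers. Since $d_j\leq\dim V$, the condition $1\geq\lambda_1>\cdots>\lambda_k>0$ is then equivalent to
\[
-1<\frac{v_1}{d_1}<\cdots<\frac{v_k}{d_k}\leq0 .
\]
Every such collection with $\mathcal{T}_X(\beta,n')\neq\emptyset$ arises from some $\lambda$, by taking direct sums. The theorem follows, with the summands ordered by decreasing $\sum_j(v_j-\epsilon d_j)^2/d_j$.
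\end{proof}

\end{document}
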